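# The higher-order Szegő theorem for scalar and matrix measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the matrix measures on the unit circle for which $\int H\log\det w>-\infty$, where $H$ is an arbitrary nonnegative trigonometric polynomial. The criterion is that finitely many explicit local expressions in the Verblunsky coefficients are square summable. This solves Simon's higher-order Szegő problem, and it is new already for scalar measures. In the scalar case we also prove an exact sum rule, for every weight with integrable logarithm, all of whose terms are squares. Finally, we determine exactly for which multiplicities of the zeros of $H$ Lukic's conjecture holds for all positions of the zeros.

## 1. Introduction

Let $\mathbb M$ be the space of complex $p\times p$ matrices, $|\cdot|$ the Hilbert–Schmidt norm, and $\mathbb B\subset\mathbb M$ the open unit ball of the operator norm. Integrals over the circle are taken against $d\theta/2\pi$ unless stated otherwise, and $[z^l]$ extracts a Taylor coefficient.

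Let $d\mu=w\,d\theta/2\pi+d\mu_s$ be a nontrivial positive $\mathbb M$-valued measure on the unit circle, of total mass $1$. Its Schur function $f$ is defined by
$$\int\frac{e^{i\theta}+z}{e^{i\theta}-z}\,d\mu=(1+zf)(1-zf)^{-1}.$$
The Schur iterates $f_n$ and the Verblunsky coefficients $\alpha_n\in\mathbb B$ are defined by
$$f_0=f,\qquad \alpha_n=f_n(0),\qquad f_n=\varphi_{\alpha_n}(zf_{n+1}),\tag{1.1}$$
where
$$\varphi_\alpha(Z)=\alpha+(1-\alpha\alpha^*)^{1/2}Z(1+\alpha^*Z)^{-1}(1-\alpha^*\alpha)^{1/2}.$$

The Szegő–Verblunsky theorem, extended to matrices in [DGK], says that $\int\log\det w>-\infty$ if and only if $\alpha\in\ell^2$. Now fix distinct unimodular numbers $\lambda_1,\dots,\lambda_K$ and integers $m_1\ge\dots\ge m_K\ge1$, and put
$$P(z)=\prod_{i=1}^K(1-\lambda_iz)^{m_i},\qquad d=\sum_i m_i,\qquad M=m_1 .$$
Every nonzero nonnegative trigonometric polynomial that vanishes somewhere is comparable to such a $|P|^2$. The *higher-order Szegő problem* [S, §2.8] asks for summability conditions on $\alpha$ equivalent to
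$$\int|P|^2\log\det w>-\infty.\tag{Sz}$$

### Previous results

Let $(S\alpha)_n=\alpha_{n+1}$. For $p=1$, Simon conjectured that (Sz) is equivalent to $\alpha\in\ell^{2M+2}$ together with $\prod_i(S-\lambda_i)^{m_i}\alpha\in\ell^2$. He proved this for $d=1$. Simon and Zlatoš [SZ] proved it for $d=2$, and Golinskii and Zlatoš [GZ] proved it assuming $\alpha\in\ell^4$.

Lukic [L1] disproved the conjecture for multiplicities $(2,1)$. He conjectured instead that (Sz) is equivalent to
$$\alpha=\beta_1+\dots+\beta_K,\qquad \beta_i\in\ell^{2m_i+2},\qquad (S-\lambda_i)^{m_i}\beta_i\in\ell^2.\tag{Lu}$$
For $K=1$, a partial result is in [L2], Yan [Y1] proved that (Lu) implies (Sz), and the converse is the subject of a recent preprint of Piao [P]. Breuer, Simon and Zeitouni [BSZ] proved that (Lu) implies (Sz) for $(2,1)$, with antipodal zeros and real $\alpha$.

A proof of the full conjecture was announced in [X1], but Yan [Y2] has since given a counterexample with multiplicities $(3,3)$. He leaves open what the correct conditions are. The general sum rules of [DK, BSZ] express (Sz) through the partial sums of a series whose terms have no evident sign, so they do not give summability conditions. For $p>1$, the only case I know to have been treated is $d=1$, by Rouault [R].

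### New results

For $0\le j<k$ define
$$c_{k,j}(n)=[z^{d-j}]\;P(z)\,f_n(z)^{\otimes k}.\tag{1.2}$$
By (1.1) this is an explicit function of $\alpha_n,\dots,\alpha_{n+d}$. For $p=1$ the tensor power is an ordinary power, and $c_{k,j}(n)$ is a polynomial in these coefficients and their conjugates.

**Theorem A.** *For every $p$ and every $P$, condition (Sz) holds if and only if*
$$\alpha\in\ell^{2M+2}\qquad\text{and}\qquad c_{k,j}\in\ell^2\quad\text{for }0\le j<k\le M .$$

The linear part of $c_{1,0}$ is $\prod_i(S-\lambda_i)^{m_i}\alpha$, and the other $c_{k,j}$ have no linear part. So Simon's conjecture is what one obtains by linearizing the $c_{k,j}$.

In the scalar case there is an exact identity behind Theorem A. Recall that every weight $H\ge0$ with $H,\log H\in L^1$ equals $|D|^2$ for some $D$ in the Hardy space $H^2$.

**Theorem B.** *Let $p=1$ and $D\in H^2$. Then, in $[0,\infty]$,*
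$$\int|D|^2\log\frac1{1-|f|^2}=\sum_{k\ge1}\frac1k\sum_{j\ge k}|\langle z^jf^k,D\rangle|^2+\sum_{n\ge0}\sum_{k\ge1}\frac1k\sum_{j=0}^{k-1}|\langle z^jf_n^k,D\rangle|^2 .$$

The choice $D=1$ gives Verblunsky's formula, and a Poisson weight gives the entropy formula of Bessonov and Denisov [BD]. For $D=z^d\overline P$ on the circle, the first sum is finite and $\langle z^jf_n^k,D\rangle=c_{k,j}(n)$.

**Theorem C.** *Let $p\ge1$.*

1. *If $K=1$, or $m_1\le2$, or $(m_1,\dots,m_K)=(3,1,\dots,1)$, then (Sz) and (Lu) are equivalent for all positions of the zeros.*
2. *For all other multiplicities, (Lu) fails to imply (Sz) whenever $\lambda_1^2\bar\lambda_2\notin\{\lambda_1,\dots,\lambda_K\}$.*

We do not decide Lukic's conjecture for the exceptional positions in part 2, although Theorem A applies to them.

Theorem A also describes invariant phase spaces for the non-Abelian Toeplitz lattice of Ariznabarreta and Mañas [AM]. Its Hermitian flows act by $d\mu\mapsto e^{T}d\mu\,e^{T^*}$, with $T$ a matrix Laurent polynomial. After normalization this changes $\log\det w$ by a bounded function, so these flows preserve the conditions of Theorem A.

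### Method

Theorem B follows from the conformal invariance of the Dirichlet integral. A related Hilbert space representation of the logarithmic energy is used for a different purpose in [X2].

For matrices the corresponding quadratic forms are indefinite, and necessity in Theorem A takes more work. In §3 we prove that the continuum limit of the sum rule is coercive. In §4 we turn this into a pointwise inequality, using a Möbius invariant storage function in the sense of Willems [W]. In §5 we apply that inequality at each zero of $P$. Theorem C is proved in §6.

## 2. Sum rules

Throughout, $g_n=zf_n$.

### 2.1. Proof of Theorem B

For a scalar Schur function $u$ and $j\in\mathbb Z$, put
$$A_j(u)=\sum_{k\ge1}\frac1k|\langle z^ju^k,D\rangle|^2.$$
By Parseval's identity for $\bar Dg_0^k$, the left side of the theorem is $\sum_{j\in\mathbb Z}A_j(g_0)$. The terms with $j\ge0$ give the first sum on the right.

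Let $j<0$, so that $\langle z^j,D\rangle=0$. Then $A_j(u)^{1/2}$ is the supremum of $|\langle z^j\,\Phi\circ u,D\rangle|$ over all $\Phi=\sum_{k\ge0}\Phi_kz^k$ holomorphic near the closed disc with $\sum k|\Phi_k|^2\le1$. The last sum is the Dirichlet integral, which is invariant under automorphisms of the disc. Hence
$$A_j(f_n)=A_j(g_{n+1})\qquad(j<0).$$

Let $T_J=\sum_{j=-J}^{-1}A_j$, and let $h_n$ be the $n$-th term of the last sum in the theorem. Since $z^jg_n^k=z^{j+k}f_n^k$ and $k\geq1$,
$$T_\infty(g_n)=h_n+T_\infty(g_{n+1}),\qquad T_J(g_n)\le h_n+T_{J-1}(g_{n+1}).$$
Therefore $T_J(g_0)\le\sum_{n<J}h_n\le T_\infty(g_0)$. Let $J\to\infty$. ∎

### 2.2. Matrix preliminaries

We use the following standard facts; see [DPS]. The map $\mu\mapsto\alpha$ is a bijection onto the sequences in $\mathbb B$. The map $\varphi_\alpha$ is the linear fractional action of an element of $U(p,p)$, its inverse is $\varphi_{-\alpha}$, and on $\overline{\mathbb B}$
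$$\det\big(1-\varphi_\alpha(Z)\varphi_\alpha(Y)^*\big)=\frac{\det(1-\alpha\alpha^*)\,\det(1-ZY^*)}{\det(1+\alpha^*Z)\,\overline{\det(1+\alpha^*Y)}} .\tag{2.1}$$
Also $\det w=\det(1-ff^*)\,|\det(1-zf)|^{-2}$ almost everywhere.

The function $\det(1-zf)$ is a nonzero element of $H^\infty$, so $\log|\det(1-zf)|\in L^1$. Thus (Sz) is equivalent to $E(f)<\infty$, where
$$E(f)=-\int|P|^2\log\det(1-ff^*)\in[0,\infty].$$

We also use the matrix Rakhmanov theorem [VA]: *if $\det w>0$ almost everywhere, then $\alpha_n\to0$.*

By (1.1), $[z^l]f_n$ is a bounded, odd, real-analytic function of $(\alpha_n,\dots,\alpha_{n+l})$, with linear part $\alpha_{n+l}$. Consequently
$$|c_{k,j}(n)|\le(C\hat\alpha_n)^k,\qquad \hat\alpha_n:=\max_{0\le l\le d}|\alpha_{n+l}|.\tag{2.2}$$

Let $\Gamma_k$ be the cyclic permutation of the factors of $(\mathbb C^p)^{\otimes k}$, so that $\operatorname{tr}(\Gamma_kY^{\otimes k})=\operatorname{tr}Y^k$. Define a Hermitian quadratic form on $\mathbb M^{\otimes k}$ by
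$$B_k(A)=\operatorname{Re}\operatorname{tr}(\Gamma_kAA^*).$$
Then $|B_k(A)|\le|A|^2$ and $B_1(A)=|A|^2$. Put
$$h_n=\sum_{k\ge1}\frac1k\sum_{j=0}^{k-1}B_k(c_{k,j}(n)),\qquad Q(u)=\sum_{k\ge1}\frac1k\sum_{j=0}^dB_k\big([z^j]Pu^{\otimes k}\big).$$

**Proposition 2.1.** *If $\alpha_n\to0$, then $E(f)=Q(g_0)+\lim_{N\to\infty}\sum_{n<N}h_n$, the value $+\infty$ being allowed. This also holds for $P=1$.*

*Proof.* Let $\Lambda(Z,Y)=-\log\det(1-ZY^*)=\sum_k\frac1k\operatorname{tr}(ZY^*)^k$. If $u$ is a Schur function with $u(0)\in\mathbb B$, the series for $\Lambda(u(z),u(\zeta))$ converges uniformly near $z=\zeta=0$. Hence the series for $Q(u)$ converges, and
$$Q(u)=\sum_{j=0}^d[z^j\bar\zeta^j]\;P(z)\overline{P(\zeta)}\,\Lambda(u(z),u(\zeta)).$$

By (2.1), replacing $u$ by $\varphi_\alpha\circ u$ adds to $\Lambda(u(z),u(\zeta))$ a term $a(z)+\overline{a(\zeta)}$ with $a\in H^\infty$. Since $\deg P=d$, this adds the same number $2\operatorname{Re}\langle Pa,P\rangle$ to $Q(u)$ and to $E(u)$. So $E-Q$ takes the same value at $f_n$ and at $g_{n+1}$.

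We also have $E(g_n)=E(f_n)$ and $Q(f_n)-Q(g_n)=h_n$. Therefore
$$E(f)=Q(g_0)+\sum_{n<N}h_n+E(f_N)-Q(g_N).\tag{2.3}$$
As $E(f_N)\ge0$ and $Q(g_N)\to0$, we get $E(f)\ge Q(g_0)+\limsup\sum_{n<N}h_n$.

For the reverse inequality we use semicontinuity, as in [KS]. Let $f^{[N]}$ have coefficients $\alpha_0,\dots,\alpha_{N-1},0,0,\dots$. By (2.3) and (2.2),
$$E(f^{[N]})=Q(g_0)+\sum_{n<N-d}h_n+o(1).$$
The function $-\log\det(1-ZZ^*)=-\log\det\left(\begin{smallmatrix}1&Z\\Z^*&1\end{smallmatrix}\right)$ is convex and nonnegative on $\overline{\mathbb B}$. By Fatou's lemma and convexity, $E$ is weakly lower semicontinuous on the $\overline{\mathbb B}$-valued functions in $L^2$. Since $f^{[N]}\to f$ weakly, $E(f)\le Q(g_0)+\liminf\sum_{n<N}h_n$. ∎

**Proof of sufficiency in Theorem A.** By (2.2), for large $n$,
$$|h_n|\le\sum_{j<k\le M}|c_{k,j}(n)|^2+C\hat\alpha_n^{2M+2}.$$
This is summable, so $E(f)<\infty$ by Proposition 2.1. ∎

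## 3. Coercivity of the continuum limit

### 3.1. Expansion at one zero

Let $P=(1-z)^m$ and $s=z/(1-z)$, and write $g_n=\sum_{l\ge1}a_l(n)s^l$. Put $\Delta=S-1$ and
$$\mathcal N(\alpha,Z)=\varphi_\alpha(Z)-\alpha-Z=-Z\alpha^*Z+O(|\alpha|^2|Z|).$$
Since $1/z=1+1/s$, equation (1.1) gives
$$a_1(n)=\alpha_n,\qquad a_{l+1}(n)=\Delta a_l(n)+[s^l]\,\mathcal N(\alpha_n,g_{n+1}).\tag{3.1}$$
Changing variables from $z$ to $s$ in Cauchy's formula gives
$$c_{k,j}(n)=[s^{m+k-j}]\,(1+s)^{k-j-1}g_n^{\otimes k}.\tag{3.2}$$
This is $[s^{m+1}]g_n^{\otimes k}$ plus a linear combination of higher coefficients of $g_n^{\otimes k}$.

For a function $q:\mathbb R\to\mathbb M$, define $q_1=q$, and define $q_2,q_3,\dots$ by
$$q_l'=q_{l+1}+\sum_{a+b=l,\ a,b\ge1}q_aq_1^*q_b.\tag{3.3}$$
Then $q_l$ is $q^{(l-1)}$ plus a polynomial in lower derivatives and their adjoints. It is homogeneous of weight $l$ if $q^{(i)}$ is given weight $i+1$. Conversely, $q^{(l-1)}$ is a polynomial of weight $l$ in $q_1,\dots,q_l$ and their adjoints.

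For $x=(q_1,\dots,q_m)\in\mathbb M^m$, $u\in\mathbb M$ and $k\ge2$, set
$$\kappa(x)=\max_{l\le m}|q_l|^{1/l},\qquad v_k(x)=[s^{m+1}](q_1s+\dots+q_ms^m)^{\otimes k},$$
$$e(x,u)=|u|^2+\sum_{k=2}^{m+1}B_k(v_k(x)),\qquad \nu(x,u)=|u|^2+\kappa(x)^{2m+2}.$$
Note that $|v_k|\le C\kappa^{m+1}$, and that $v_k=0$ for $k>m+1$. Along a function $q$ we evaluate these quantities at $u=q_{m+1}$. Put $H_m(q)=\int_{\mathbb R}e\,dt$ and $H_0(q)=\int|q|^2dt$.

**Proposition 3.1.** *For each $m\ge1$ there is $\delta_m>0$ such that $H_m(q)\ge\delta_m\int\nu\,dt$ for all compactly supported $q$ in the Sobolev space $W^{m,2}(\mathbb R;\mathbb M)$.*

### 3.2. Proof of Proposition 3.1

*Step 1: positivity.* Let $q\in C_c^\infty(0,\infty)$ and $\alpha_n=\varepsilon q(\varepsilon n)$. Induction in (3.1) gives $a_l(n)=\varepsilon^lA_l(\varepsilon n,\varepsilon)$, where $A_l$ is smooth and $A_l(t,0)=q_l(t)$. By (3.2) and (2.2),
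$$h_n=\varepsilon^{2m+2}\big(e|_{t=\varepsilon n}+O(\varepsilon)\big).$$
Only $O(1/\varepsilon)$ of the $h_n$ are nonzero, and $Q(g_0)=0$ for small $\varepsilon$. Proposition 2.1 therefore gives, for every $m\ge0$,
$$H_m(q)=\lim_{\varepsilon\to0}\varepsilon^{-2m-1}\int|1-z|^{2m}\big(-\log\det(1-ff^*)\big).$$
Using $|1-z|^{2m-4}(|1-z|^2-\tau\varepsilon^2)^2\ge0$ for the second inequality, we obtain
$$H_m\ge0,\qquad H_m\ge2\tau H_{m-1}-\tau^2H_{m-2}\quad(m\ge2,\ \tau>0).\tag{3.4}$$
By translation and density, these hold for all $q$ in the proposition.

*Step 2: two elementary facts.* By (3.3), the derivative of $|q_l|^{(2m+1)/l}$ is $O(\nu)$ for $l\le m$. Hence
$$\sup\kappa^{2m+1}\le C\int\nu.\tag{3.5}$$

Next, given $q$ on $I=[a,b]$, we define its *completion* $q^I\in W^{m,2}(\mathbb R)$. To the right of $b$, take the Taylor polynomial of $q$ at $b$ of degree $m-1$, multiplied by $\chi(\kappa(b)(t-b))$. Here $\chi$ is a fixed smooth cutoff, supported in $[-1,1]$ and equal to $1$ near $0$. If $\kappa(b)=0$, the extension is zero. Do the same to the left of $a$.

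The right tail has length at most $1/\kappa(b)$, and on it $|q_l|\le C\kappa(b)^l$ for $l\le m+1$. So
$$H_m(q^I)\le\int_Ie+C_0\big(\kappa(a)^{2m+1}+\kappa(b)^{2m+1}\big).\tag{3.6}$$

*Step 3: a single scale.* For $m=1$ we have $e=|q'|^2+\operatorname{tr}(qq^*)^2$, and the proposition is clear. Let $m\ge2$, and assume the proposition for $m-1$.

Let $J$ be an interval on which $\max\kappa=\kappa_*>0$ and $\kappa\ge\eta\kappa_*$, where $0<\eta<1$. Use tildes for quantities computed from $q^J$. The constants in this step do not depend on $\eta$. By (3.4) and the induction hypothesis,
$$H_m(q^J)\ge\int\big(2\tau\delta_{m-1}\tilde\kappa^{2m}-C\tau^2\tilde\kappa^{2m-2}\big).$$
Take $\tau=\gamma\eta^2\kappa_*^2$, with $\gamma$ a small constant. On $J$ the negative term is then at most half the positive term. Off $J$ we have $\int\tilde\kappa^{2m-2}\le C\kappa_*^{2m-3}$. Since $\tilde\kappa\le C\kappa_*$ everywhere,
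$$H_m(q^J)\ge c\eta^2\int\tilde\kappa^{2m+2}-C\eta^4\kappa_*^{2m+1}.$$
Now $\nu\le e+C\kappa^{2m+2}$ and $H_m\ge0$, so
$$\eta^2\int\tilde\nu\le CH_m(q^J)+C\eta^4\kappa_*^{2m+1}.$$
By (3.5) the last term can be absorbed when $\eta$ is small. This gives
$$H_m(q^J)\ge c_1\eta^2\Big(\int_J\nu+\kappa_*^{2m+1}\Big).\tag{3.7}$$
Fix $\eta$ so small that also $c_1\eta^2\ge4C_0\eta^{2m+1}$, and let $\delta_m=c_1\eta^2$.

*Step 4: removing the scales one at a time.* For $I=[a,b]$ put
$$\mathcal D(I)=\int_I(e-\delta_m\nu)+C_0\big(\kappa(a)^{2m+1}+\kappa(b)^{2m+1}\big).$$
By (3.4) and (3.6), $\mathcal D(I)\ge-\delta_m\int_I\nu$.

Suppose $\kappa_*=\max_I\kappa>0$. Let $J$ be a component of $\{t\in I:\kappa\ge\eta\kappa_*\}$ containing a maximum point. By (3.6) and (3.7), $\mathcal D(J)\ge4C_0(\eta\kappa_*)^{2m+1}$. The closure of $I\setminus J$ consists of at most two intervals $I'$, and $\kappa=\eta\kappa_*$ at the new endpoints. Hence
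$$\mathcal D(I)\ge\sum_{I'}\mathcal D(I').$$

Start from an interval $I_0$ containing the support of $q$. Fix $\varepsilon>0$, and repeat this operation on every remaining interval with $\max\kappa>\varepsilon$. By uniform continuity of $\kappa$, each operation either deletes a whole interval or removes a piece of length bounded below. So the process stops, and
$$\int(e-\delta_m\nu)=\mathcal D(I_0)\ge-\delta_m\int_{\{\kappa\le\varepsilon\}}\nu.$$
The right side tends to $0$ with $\varepsilon$, because $q_{m+1}=0$ almost everywhere on $\{\kappa=0\}$. ∎

## 4. An invariant storage function

Fix $m\ge1$. A *jet* is a polynomial $X(s)=q_0+q_1s+\dots+q_ms^m$ with $q_0\in\mathbb B$, taken modulo $s^{m+1}$. We also write $X=(q_0,x)$. Automorphisms of $\mathbb B$ act on jets by composition.

**Lemma 4.1.** *There are $\delta\in(0,1)$ and a real $C^1$ function $W$ on jets with the following properties.*

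- **(W1)** $W(X(r\,\cdot))=r^{2m+1}W(X)$ *for* $r>0$.
- **(W2)** $W(\varphi_\alpha\circ X)=W(\lambda X)=W(X)$ *for* $\alpha\in\mathbb B$ *and* $|\lambda|=1$.
- **(W3)** *For all $x\in\mathbb M^m$ and $u\in\mathbb M$,*
$$dW(0,x)[x,u]+e(x,u)\ge\delta\,\nu(x,u).$$

*Here $[x,u]$ is the direction with components $\dot q_l=q_{l+1}$ for $0\le l<m$, and $\dot q_m=u$.*

*Proof.* Write the equations (3.3) for $l\le m$ as $x'=F(x,u)$. Let $\delta'=\min(\delta_m,1)/2$. Define
$$V(x)=\inf\int_0^\infty(e-\delta'\nu)\,dt,$$
where the infimum is over $q\in W^{m,2}(0,\infty)$ with bounded support and $(q_1,\dots,q_m)(0)=x$.

The completion construction gives $V(x)\le C\kappa(x)^{2m+1}$. Completing a competitor to the left of $0$ and applying Proposition 3.1 gives
$$\int_0^\infty(e-\delta'\nu)\ge\delta'\int_0^\infty\nu-C\kappa(x)^{2m+1}.$$
So $V$ is finite. Moreover, for $x$ in a bounded set, near-minimizers have bounded $\int\nu$, and hence bounded $\kappa$ by (3.5).

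Given such a near-minimizer, we can change its initial state from $x$ to $y$ by adding a cut-off polynomial of size $O(|x-y|)$ supported in $[0,1]$. This changes the integral by $O(|x-y|)$. So $V$ is locally Lipschitz.

Write $r\cdot x=(r^lq_l)_l$. The substitution $q\mapsto rq(r\,\cdot)$ shows that $V(r\cdot x)=r^{2m+1}V(x)$. Also, $V$ is invariant under $q_l\mapsto Uq_lU'$ for unitary $U,U'$.

For any smooth $q$, concatenation gives
$$V(x(0))\le\int_0^t(e-\delta'\nu)+V(x(t)).$$
The values $x(0)$ and $q_{m+1}(0)$ can be prescribed freely. Hence, wherever $V$ is differentiable,
$$dV(x)[F(x,u)]+e(x,u)\ge\delta'\nu(x,u)\quad\text{for all }u.\tag{4.1}$$

We now smooth $V$. Let $\varrho(x)=(\sum_l|q_l|^{2m!/l})^{1/(2m!)}$, let $\chi_\varepsilon$ be a radial mollifier supported in $|y|\le\varepsilon$, and put
$$W_0(x)=\int V(x+\varrho(x)\cdot y)\,\chi_\varepsilon(y)\,dy.$$
This function has the homogeneity and invariance of $V$, and is smooth away from $0$. It is $C^1$ everywhere, because its partial derivatives are homogeneous of positive degree.

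On the compact set $\{\varrho=1\}$ we have $dW_0(x)=\int dV(x+y)\chi_\varepsilon(y)\,dy+O(\varepsilon)$. So on that set $W_0$ satisfies (4.1) up to an error $O(\varepsilon)(1+|u|)$. For small $\varepsilon$ it therefore satisfies (4.1) with $\delta=\delta'/2$ in place of $\delta'$. By homogeneity and continuity this holds for all $x$.

Finally, let $W(X)$ be the value of $W_0$ at the coefficients of $s,\dots,s^m$ in $\varphi_{-q_0}\circ X$. Property (W1) is clear. Property (W2) holds because an element of $U(p,p)$ fixing $0$ acts by $Z\mapsto UZU'$.

For (W3), let $X=(0,x)$ and $Y=q_1+q_2s+\dots+q_ms^{m-1}+us^m$. Then
$$\varphi_{-\varepsilon q_1}(X+\varepsilon Y)=X+\varepsilon\,(Y-q_1+Xq_1^*X)+O(\varepsilon^2).$$
The coefficients of $s,\dots,s^m$ in the bracket form $F(x,u)$. Thus $dW(0,x)[x,u]=dW_0(x)[F(x,u)]$, which gives (W3). ∎

## 5. Necessity in Theorem A

### 5.1. Rational functions with denominator $P$

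Let $s_i=\lambda_iz/(1-\lambda_iz)$. Choose $s_0>1$ so large that the discs $\{|s_i|\ge s_0\}$ around the points $\bar\lambda_i$ are disjoint and miss $\{|z|\le\frac12\}$. Let $\Omega$ be the subset of the Riemann sphere on which all $|s_i|\le s_0$.

For $G$ holomorphic near $\Omega$, let $G_{i,l}$ be the coefficient of $s_i^l$ in its Laurent expansion on $|s_i|=s_0$. By Liouville's theorem,
$$G=G(0)+\sum_i\sum_{l\ge1}G_{i,l}s_i^l\quad\text{on }\Omega.\tag{5.1}$$

Let $\mathcal R$ be the space of (vector-valued) functions $A/P$, with $A$ a polynomial of degree at most $d$. Equivalently, $G\in\mathcal R$ when $G_{i,l}=0$ for all $i$ and all $l>m_i$. An element of $\mathcal R$ is determined by its Taylor coefficients at $0$ up to order $d$, and these can be prescribed freely.

For $R\in\mathcal R$, its *$i$-th jet* is $X_i(s)=\sum_{l=0}^{m_i}R_{i,l}s^l$. With $\|R\|=\sup_\Omega|R|$,
$$R=X_i(s_i)+O(\|R\|/|s_i|)\qquad\text{for }|s_i|\ge s_0.\tag{5.2}$$

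**Lemma 5.1.** *Let an $\mathbb M$-valued $R\in\mathcal R$ and a number $\sigma>0$ vary so that $\|R\|\to0$, $\sigma\to0$, and*
$$R_{i,l}=O(r_i^l)\quad(1\le l\le m_i),\qquad r_i:=\sigma^{1/(m_i+1)}.$$
*Let $\Phi$ be holomorphic on $\{|Z|<\frac14\}$, with values in a finite-dimensional Hilbert space and $|\Phi|\le1$. Then, uniformly in $\Phi$:*

(a) $(\Phi\circ R)_{i,l}=[s^l]\Phi(X_i(s))+o(r_i^{l+1})$ *and* $[s^l]\Phi(X_i(s))=O(r_i^l)$, *for* $0\le l\le m_i+1$.

(b) *There is $R'\in\mathcal R$ such that, on $\Omega$,*
$$\Phi\circ R=R'+\sum_i\gamma_is_i^{m_i+1}+o(\sigma),\qquad \gamma_i=[s^{m_i+1}]\,\Phi\big(X_i(s)-X_i(0)\big)=O(\sigma).$$

*Proof.* Choose a constant $b>0$ such that eventually $|X_i(s)|\le\frac1{16}$ for $|s|\le b/r_i$. By (5.2), $|R|\le\frac18$ on the annulus $s_0\le|s_i|\le b/r_i$. So the Laurent coefficients of $\Phi\circ R$ can be computed on the outer circle.

The function $\Phi$ is uniformly Lipschitz on $|Z|\le\frac18$. On the outer circle, therefore,
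$$\Phi\circ R=\Phi(X_i)+o(r_i),\qquad \Phi(X_i)=\Phi(X_i-X_i(0))+o(1).$$
Cauchy's estimates give (a), and also $(\Phi\circ R)_{i,m_i+1}=\gamma_i+o(\sigma)$. They further give $|(\Phi\circ R)_{i,l}|\le(r_i/b)^l$ for all $l\geq 0$. So the terms of (5.1) with $l\ge m_i+2$ sum to $o(\sigma)$, which proves (b). ∎

### 5.2. The Schur algorithm on jets

Assume (Sz). Then $\det w>0$ almost everywhere, so $\alpha_n\to0$.

Write $c_n=c_{1,0}(n)$. Let $R_n\in\mathcal R$ agree with $g_n$ modulo $z^{d+1}$, and put
$$\tilde R_n=R_n/z+c_nz^d/P\in\mathcal R.\tag{5.3}$$
Then $\tilde R_n$ agrees with $f_n$ modulo $z^{d+1}$, so
$$R_{n+1}\equiv\varphi_{-\alpha_n}\circ\tilde R_n\pmod{z^{d+1}}.\tag{5.4}$$
Put $q_{i,l}(n)=(R_n)_{i,l}$, and let $X_i(n)=(q_{i,0}(n),x_i(n))$ be the $i$-th jet of $R_n$. We have $R_n\to0$ and $c_n\to0$, and
$$\alpha_n=R_n'(0)=\sum_i\lambda_iq_{i,1}(n).\tag{5.5}$$

When $\kappa,v_k,e,W$ are applied to the $i$-th jet, they are taken with $m=m_i$. Let $\delta$ be the least of the corresponding constants in Lemma 4.1. Define
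$$\pi_i=\prod_{i'\ne i}(1-\lambda_{i'}\bar\lambda_i)^{m_{i'}},\qquad u_i(n)=\frac{\bar\lambda_i^{\,d+1}c_n}{\pi_i},$$
and, for large $n$,
$$\mathcal W_n=\sum_i|\pi_i|^2\,W(X_i(n)).$$

Fix a large integer $L$, to be chosen below. Consider the blocks $I=\{n_0,\dots,n_0+L-1\}$ with $n_0\in L\mathbb N$. For each block put
$$x_i=x_i(n_0),\qquad \mathcal K=\sum_i\kappa(x_i)^{2m_i+2},\qquad\sigma^2=\mathcal K+\sum_{n\in I}|c_n|^2,\qquad r_i=\sigma^{1/(m_i+1)}.$$
We claim that, for all sufficiently distant blocks,
$$\sum_{n\in I}h_n+\mathcal W_{n_0+L}-\mathcal W_{n_0}\ge\frac\delta4\,\sigma^2.\tag{5.6}$$

If $\sigma=0$, then (5.3)–(5.5) give $R_n=0$ for $n_0\le n\le n_0+L$, and both sides vanish. So let $\sigma>0$. Below, $o(\cdot)$ refers to $n_0\to\infty$ with $L$ fixed; in this limit $\sigma\to0$.

*Step 1: evolution of the jets.* Let $n\in I$. Suppose that $q_{i,l}(n)=O(r_i^l)$ for all $i$ and $1\le l\le m_i$, as is true for $n=n_0$. Drop the index $i$, and in this step and the next write $q_{m+1}(n)=u(n)$.

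We have $1/z=\lambda(1+1/s)$, and the coefficient of $s^m$ in $z^d/P$ is $\bar\lambda^d/\pi$. Also $c_n=O(r^{m+1})$, which is $o(r^{l+1})$ for $l<m$. By (5.3), the jet $\tilde X$ of $\tilde R_n$ therefore satisfies
$$[s^l]\tilde X=\lambda\big(q_l(n)+q_{l+1}(n)\big)+o(r^{l+1}),\qquad0\le l\le m.\tag{5.7}$$

On $|Z|<\frac14$ we have $\varphi_{-\alpha_n}-\mathrm{id}=o(1)$. Apply Lemma 5.1 to $\tilde R_n$ and a normalized multiple of this map. Part (b) shows that $\varphi_{-\alpha_n}\circ\tilde R_n$ is within $o(\sigma)$ of an element of $\mathcal R$ on $\Omega$. By (5.4), it is then within $o(\sigma)$ of $R_{n+1}$. Part (a) now gives
$$q_l(n+1)=[s^l]\,\varphi_{-\alpha_n}(\tilde X)+o(r^{l+1}),\qquad0\le l\le m.\tag{5.8}$$
It also gives $[s^l]\varphi_{-\alpha_n}(\tilde X)=[s^l]\tilde X+o(r^l)$. Hence $q_l(n+1)=\lambda q_l(n)+o(r^l)$.

By induction, (5.7) and (5.8) hold throughout the block, and
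$$q_l(n)=\lambda^{n-n_0}q_l(n_0)+o(r^l),\qquad1\le l\le m,\quad n\in I.\tag{5.9}$$

*Step 2: the increment of $W$.* Consider jets with $q_0=o(1)$ and $q_j=O(r^j)$ for $j\geq1$. By (W1) and the continuity of $dW$, the derivative $\partial W/\partial q_l$ is $O(r^{2m+1-l})$ at such jets. For the same reasons, it changes by $o(r^{2m+1-l})$ when each $q_j$, $0\le j\le m$, changes by $o(r^j)$.

Recall that $r^{2m+2}=\sigma^2$. By (5.8), (W2) and (5.7),
$$W(X(n+1))=W(\bar\lambda\tilde X)+o(\sigma^2)=W(X(n))+dW(0,x(n))[x(n),u(n)]+o(\sigma^2).$$
Use (5.9) and the phase invariance of $W$, and sum over the block. Restoring the index $i$, we get
$$W(X_i(n_0+L))-W(X_i(n_0))=L\,dW(0,x_i)[x_i,\hat u_i]+o(\sigma^2),\tag{5.10}$$
where $\hat u_i=L^{-1}\sum_{n\in I}\lambda_i^{-(n-n_0)}u_i(n)$.

The vectors $L^{-1/2}(\lambda_i^{n-n_0})_{n\in I}$, $1\le i\le K$, have Gram matrix $1+O(1/L)$. Hence
$$L\sum_i|\pi_i|^2|\hat u_i|^2\le(1+C/L)\sum_{n\in I}|c_n|^2,\tag{5.11}$$
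with $C$ independent of $L$.

*Step 3: the energy of the block.* Let $k\ge2$ and $1\le j\le k$. Then $c_{k,k-j}(n)=[z^{d+j}]Pg_n^{\otimes k}$. We have $R_n=\alpha_nz+O(z^2)$ and $g_n=R_n+c_nz^{d+1}+O(z^{d+2})$. So replacing $g_n$ by $R_n$ changes this coefficient by at most
$$k|\alpha_n|^{k-1}|c_n|=o(2^{-k}\sigma),$$
uniformly in $k$.

Apply Lemma 5.1(b) to $R_n$ with $\Phi(Z)=(4Z)^{\otimes k}$. On $\Omega$ it gives
$$R_n^{\otimes k}=R'+\sum_iv_k(x_i(n))\,s_i^{m_i+1}+o(4^{-k}\sigma),\qquad R'\in\mathcal R.$$
Here $[z^{d+j}]PR'=0$ and $[z^{d+j}]Ps_i^{m_i+1}=\pi_i\lambda_i^{d+j}$. Estimating the error on $|z|=\frac12$ and using (5.9), we obtain, uniformly in $k$,
$$c_{k,k-j}(n)=\sum_i\pi_i\,\lambda_i^{\,d+j+k(n-n_0)}\,v_k(x_i)+o(2^{-k}\sigma).\tag{5.12}$$
The main term vanishes for $k>M+1$.

As $n$ runs over $I$ and $j$ over $1,\dots,k$, the exponent $j+k(n-n_0)$ runs once over $1,\dots,kL$. So the cross terms between different $i$ in $\sum_{n,j}B_k(c_{k,k-j}(n))$ carry bounded geometric sums. Thus
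$$\sum_{n\in I}h_n\ge\sum_{n\in I}|c_n|^2+L\sum_i|\pi_i|^2\sum_{k\ge2}B_k(v_k(x_i))-C\mathcal K-o(\sigma^2),\tag{5.13}$$
again with $C$ independent of $L$.

*Step 4: conclusion.* By (W3),
$$dW(0,x_i)[x_i,\hat u_i]+\sum_{k\ge2}B_k(v_k(x_i))\ge\delta\kappa(x_i)^{2m_i+2}-(1-\delta)|\hat u_i|^2.$$
Combining this with (5.10), (5.11) and (5.13), the left side of (5.6) is at least
$$\big(1-(1-\delta)(1+C/L)\big)\sum_{n\in I}|c_n|^2+\big(\delta L\min_i|\pi_i|^2-C\big)\mathcal K-o(\sigma^2).$$
Choose $L$ so that both coefficients are at least $\delta/2$. This proves (5.6).

Now sum (5.6) over the blocks. We have $\mathcal W_n\to0$, and $\sum h_n$ converges by Proposition 2.1. So the numbers $\sigma^2$ are summable over the blocks.

By the definition of $\sigma$ and by (5.12), every $c_{k,j}$ lies in $\ell^2$. By (5.9),
$$q_{i,l}\in\ell^{(2m_i+2)/l}\qquad(1\le l\le m_i).\tag{5.14}$$
Then (5.5) gives $\alpha\in\ell^{2M+2}$. This completes the proof of Theorem A. ∎

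## 6. Proof of Theorem C

Both (Lu) and (Sz) imply $\alpha\in\ell^{2M+2}$. So any analytic function of finitely many shifts of $\alpha$ agrees, modulo $\ell^2$, with its Taylor polynomial of degree $M$.

### 6.1. One zero

Replacing $f(z)$ by $f(\bar\lambda_1z)$ replaces $\alpha_n$ by $\bar\lambda_1^n\alpha_n$. So we may take $P=(1-z)^m$.

A *monomial* is a product of entries of shifted sequences $\Delta^i\alpha$ and their conjugates. Each such factor has weight $i+1$, and the weight of a monomial is the sum of the weights of its factors.

By the discrete Leibniz rule, $\Delta$ raises weight by one. Every term of $\mathcal N(\alpha,Z)$ contains a factor $\alpha$ or $\alpha^*$. So induction in (3.1) gives, modulo $\ell^2$,
$$a_l=\Delta^{l-1}\alpha+(\text{a combination of monomials of weight}\ge l\text{ with at least two factors}).\tag{6.1}$$

Assume (Lu). The discrete Gagliardo–Nirenberg inequality (see [BSZ, Y1]) says that $\alpha\in\ell^{2m+2}$ and $\Delta^m\alpha\in\ell^2$ imply
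$$\Delta^l\alpha\in\ell^{(2m+2)/(l+1)}\qquad(0\le l\le m).\tag{6.2}$$
By Hölder's inequality, every monomial of weight at least $m+1$ is then in $\ell^2$. By (3.2) and (6.1), all $c_{k,j}$ are in $\ell^2$, so (Sz) holds.

Conversely, assume (Sz). We have $a_l=q_{1,l}$ for $l\le m$, and $a_{m+1}=c_{1,0}$. By (5.14) and Theorem A, $a_l\in\ell^{(2m+2)/l}$ for $l\le m+1$.

We prove (6.2) by induction on $l$; the case $l=0$ is known. Suppose it holds below $l$. Then for every $i$, the sequence $\Delta^i\alpha$ lies in $\ell^{(2m+2)/\min(i+1,l)}$. By Hölder's inequality, every monomial of weight at least $l+1$ with at least two factors lies in $\ell^{(2m+2)/(l+1)}$. Now (6.1) for $a_{l+1}$ gives (6.2) for $l$. The case $l=m$ yields (Lu).

### 6.2. Several zeros: the positive cases

For $K\ge2$, the multiplicities in part 1 are exactly those with
$$\frac2{2m_1+2}+\frac1{2m_2+2}\ge\frac12.\tag{6.3}$$

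Let $f_n^{(1)}=\sum_l\alpha_{n+l}z^l$ and $f_n^{(3)}$ be the linear and cubic parts of $f_n$ as a function of $\alpha$. By (1.1),
$$f_n^{(3)}-zf_{n+1}^{(3)}=-Z\alpha_n^*Z-\tfrac12(\alpha_n\alpha_n^*Z+Z\alpha_n^*\alpha_n),\qquad Z=zf^{(1)}_{n+1}.\tag{6.4}$$

**(Lu) implies (Sz).** Substitute $\alpha=\sum\beta_i$ into the Taylor polynomial of $c_{k,j}$. There are three kinds of terms.

*Terms involving a single $\beta_i$.* After changing finitely many entries, $\beta_i$ is a sequence in $\mathbb B$. By §6.1 it satisfies (Sz) for $(1-\lambda_iz)^{m_i}$, and hence for $P$, since the integrand of $E$ is nonnegative. By Theorem A applied to $\beta_i$, the sum of these terms is in $\ell^2$.

*Mixed terms of degree at least three.* These are in $\ell^2$ by (6.3) and Hölder's inequality.

*Mixed quadratic terms.* These occur only for $k=2$. They are
$$[z^{d-j}]\,P\,Y_i\otimes Y_{i'}\qquad(i\ne i',\ j=0,1),\qquad Y_i=\sum_l\beta_i(n+l)z^l.$$
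By (Lu), each coefficient of $(1-\lambda_iz)^{m_i}Y_i$ of order at least $m_i$ is an $\ell^2$ sequence in $n$. So, modulo $\ell^2$ coefficients, $PY_i\otimes Y_{i'}$ is a polynomial of degree at most $d-2$. These terms are therefore in $\ell^2$.

Thus all $c_{k,j}\in\ell^2$, and Theorem A gives (Sz).

**(Sz) implies (Lu).** Let $q^{\rm lin}_{i,l}$ and $c^{\rm lin}$ be the linear parts of $q_{i,l}$ and $c=c_{1,0}$. The differences $q_{i,l}-q_{i,l}^{\rm lin}$ and $c-c^{\rm lin}$ are $O(\hat\alpha_n^3)$. Since $M\le3$, they lie in $\ell^{(2M+2)/3}\subset\ell^4$.

Put $\beta_i=\lambda_iq^{\rm lin}_{i,1}$. Then $\alpha=\sum\beta_i$ by (5.5), and $\beta_i\in\ell^{2m_i+2}$ by (5.14). Linearizing (5.3) and (5.4) gives
$$(S-\lambda_i)q_{i,l}^{\rm lin}=\lambda_iq^{\rm lin}_{i,l+1}+C_{i,l}\,c^{\rm lin}\qquad(1\le l\le m_i),\tag{6.5}$$
with constants $C_{i,l}$ and with $q^{\rm lin}_{i,m_i+1}=0$. So (Lu) follows once we know that $c^{\rm lin}\in\ell^2$. For $M\le2$ this is immediate, because $c\in\ell^2$ and $\hat\alpha^3\in\ell^2$.

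It remains to treat $(3,1,\dots,1)$. Here $\beta_i\in\ell^4$ for $i\ge2$, and $(S-\lambda_1)\beta_1\in\ell^4$ by (6.5) and (5.14). Hence $\alpha_{n+l}=\lambda_1^l\alpha_n$ modulo $\ell^4$.

Since $\ell^8\cdot\ell^8\cdot\ell^4\subset\ell^2$, the cubic part of $c_n$ agrees modulo $\ell^2$ with its value on the geometric sequence $(\lambda_1^lA)_{l\ge0}$, where $A=\alpha_n$. For that sequence (6.4) gives
$$f_0^{(3)}=-\frac{\lambda_1z}{(1-\lambda_1z)^3}\,AA^*A.$$
Then $Pf_0^{(3)}$ is a polynomial of degree at most $d-2$, so its $z^d$ coefficient is zero. Thus $c^{\rm lin}=c$ modulo $\ell^2$. This proves part 1.

### 6.3. Failure in all other cases

It suffices to treat $p=1$, since a scalar example can be multiplied by the identity matrix. Suppose (6.3) fails, so that $m_1\ge3$. Suppose also that $\lambda_*=\lambda_1^2\bar\lambda_2$ is none of the $\lambda_i$.

Choose $a>1/(2m_1+2)$ and $b>1/(2m_2+2)$ with $2a+b<\frac12$ and $a/b$ irrational. Put
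$$\alpha_n=x_n+y_n,\qquad x_n=\tfrac13\lambda_1^n(n+1)^{-a},\qquad y_n=\tfrac13\lambda_2^n(n+1)^{-b}.$$
Then (Lu) holds.

Let $G(x,y)$ be the polynomial in $x,\bar x,y,\bar y$ obtained by evaluating $c_{1,0}(0)$ on the sequence $(\lambda_1^lx+\lambda_2^ly)_{l\ge0}$. Then $c_{1,0}(n)=G(x_n,y_n)+O(1/n)$.

By (6.4), the coefficient of $x^2\bar y$ in $G$ is
$$-[z^d]\frac{\lambda_1z\,P(z)}{(1-\lambda_1z)^2(1-\lambda_*z)}=-\frac{\lambda_1\lambda_*^{d-1}P(\bar\lambda_*)}{(1-\lambda_1\bar\lambda_*)^2}\ne0 .$$

Write $G(x_n,y_n)=\sum_\gamma(n+1)^{-\gamma}T_\gamma(n)$. This is a finite sum, and each $T_\gamma$ is a finite linear combination of unimodular exponentials.

Multiplying $\alpha$ by a phase multiplies $G$ by the same phase. Since $a/b$ is irrational, it follows that only $x^2\bar y$ and $|x|^2y$ contribute to $\gamma=2a+b$. Their frequencies $\lambda_*$ and $\lambda_2$ are distinct, so $T_{2a+b}\not\equiv0$.

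The least $\gamma$ with $T_\gamma\not\equiv0$ is therefore smaller than $\frac12$, and $|T_\gamma|^2$ has positive mean. Hence $c_{1,0}\notin\ell^2$, and (Sz) fails by Theorem A. ∎
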